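\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand\R{\mathbb{R}}
\newcommand\di{\,\mathrm{d}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cN{\mathcal{N}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}
\newcommand\Mod{\mathsf{Mod}}
\newcommand\Neg{\mathsf{Neg}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Asymptotic stability of large porosity waves in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nonlinear asymptotic stability is proved for the radially symmetric solitary waves of viscous compaction in two and three space dimensions. The result holds for a bulk viscosity inversely proportional to the porosity, every permeability exponent $n>1$ and all sufficiently large wave speeds. Perturbations need not be symmetric, and they decay in the frame of the wave at any exponential rate below $\sqrt{n(n-1)/2}$. Linear stability is obtained in every dimension $d\geq2$, also for discontinuous perturbations. No step of the proof relies on numerical computation.
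\end{abstract}

\maketitle

\section{Introduction}

A buoyant fluid in creeping rock opens and closes the pores through which it moves. The basic model for this process, which goes back to \cite{McKenzie,SS84}, couples the porosity $\phi$, measured relative to its background value, with the effective pressure $u$:
\begin{equation}\label{eq:model}
\begin{aligned}
 \partial_t\phi&=-\phi^m u,\\
 0&=\nabla\cdot\phi^n(\nabla u+e_d)-\phi^m u.
\end{aligned}
\end{equation}
Here $e_d$ is the upward unit vector in $\R^d$. The exponents describe the permeability $\phi^n$ and the bulk viscosity $\phi^{-m}$, with $n\in[2,3]$ and $m\in[0,1]$ in applications. The system is known as the magma equation. It is also the viscous limit of the poroviscoelastic flows studied by Bachmayr, Boisser\'ee and Kreusser \cite{BBK}, where $m=1$ is the typical choice.

Much of the interest in \eqref{eq:model} comes from its solitary waves, or \emph{porosity waves}, which transport fluid much faster than uniform percolation. Computations since the 1980s show that planar waves break up, whereas circular waves in two dimensions and spherical waves in three dimensions emerge and persist \cite{SS86,BL89,WS}. These waves now serve as benchmarks for simulation codes \cite{SimSp}. Their physical relevance depends on their stability.

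Local well-posedness of \eqref{eq:model} was shown in \cite{SSW} for $d=1$, in \cite{ASWY} for $d\geq2$, and in \cite{BBK} for discontinuous porosities. Radial waves for $m=0$ were constructed in \cite{ASWY}. The known stability results concern $d=1$. Simpson and Weinstein \cite{SW} proved asymptotic stability for speeds close to $n$, that is, for small amplitudes; for physical exponents, their extension to other speeds depends on a numerical computation. The Hamiltonian case $n+m=0$ is treated in \cite{SWR}. For $d\geq2$ we are not aware of a stability result for any wave, even at the spectral level. There are three obstacles. No variational characterization of the waves in terms of conserved quantities is available, the Evans function of \cite{SW} is a one-dimensional tool, and the conserved energy no longer bounds the porosity.

\subsection{Novel contributions}
We consider $m=1$ and arbitrary $n>1$. Radial waves then exist for every speed $c>n$. For large $c$ they are strongly nonlinear, with peak porosity $\exp\bigl(\frac{c}{n(n-1)}+\frac dn+o(1)\bigr)$ and radius approximately $c/b_*$, where
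\[
 b_*=\sqrt{n(n-1)/2}.
\]
Our main result is that for $d\in\{2,3\}$, \emph{every sufficiently fast radial wave is nonlinearly asymptotically stable}. Let the initial perturbation be small in $H^1\cap L^\infty$ and exponentially localized ahead of the wave. Then the solution exists for all times. It converges to a nearby wave, uniformly on each half-space that moves with this wave and is bounded from below, at any prescribed exponential rate $b<b_*$. What is left behind stays small in $H^1$. The underlying linear result holds for all $d\geq2$ in a weighted $L^\infty$ space, and thus admits the jump discontinuities considered in \cite{BBK}.

The main step is the spectral analysis. Inside a large wave, a perturbation of the pressure is almost constant in space, and a perturbation of $\log\phi$ is simply transported. This reduces the eigenvalue problem to an Ornstein--Uhlenbeck equation on a plane near the top of the wave, coupled to one scalar unknown. In the limit $c\to\infty$, the rescaled eigenvalues are the numbers $0,-1,-2,\ldots$ and the roots of
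\begin{equation}\label{eq:char}
 \Lambda=1-e^{-\Lambda}.
\end{equation}
This is the characteristic equation of the delay equation $\xi'(t)=\xi(t)-\xi(t-1)$, the delay being the time in which the wave travels its own radius. The second new ingredient is a pointwise bound for the pressure behind the wave, where the porosity is controlled only by the energy.

Several ideas are taken from earlier work. Exponentially weighted norms, combined with a conserved energy, were introduced by Pego and Weinstein \cite{PW} and applied to \eqref{eq:model} in \cite{SW}. The energy is that of \cite{SSW}. The nearly Gaussian shape of large waves was observed for $d=1$ in \cite{OC}. Our weighted estimates are of Agmon type, and the pressure bound adapts the optimized cut-off functions of Bella and Sch\"affner \cite{BS}.

We do not treat moderate speeds or $m\neq1$. The nonlinear theorem requires finite energy, which excludes jumps across interfaces.

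\subsection{Outline}
Section \ref{sec:model} contains the formulation of the problem, the local theory and the description of the waves. In Section \ref{sec:linear} we prove linear stability, stated in Theorem \ref{th:linear}. Section \ref{sec:nonlinear} leads to the main result, Theorem \ref{th:main}. Two auxiliary proofs are given in the appendices.

\subsection{Notation}
Throughout, $d\geq2$, $n>1$ and $m=1$. We write $x=(y,z)\in\R^{d-1}\times\R$ and $r=|x|$, and we split vectors accordingly as $\theta=(\theta_\perp,\theta_d)$. A subscript $z$ denotes $\partial_z$, and $U'$ is the radial derivative of a radial function $U$. The ball of radius $\varrho$ about $x$ is $B_\varrho(x)$, with $B_\varrho=B_\varrho(0)$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^d)$, and $C_0$ for the continuous functions vanishing at infinity. For a parameter $a\in(0,\frac1{20}]$, let
\[
 X=\{\eta\colon \|\eta\|_X=\|e^{az}\eta\|_\infty<\infty\},\qquad X_1=H^1(\R^d)\cap L^\infty(\R^d)\cap X,
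\]
where $X_1$ carries the sum of the three norms. Constants $C$ may change from line to line.

\section{Description of the model}\label{sec:model}

\subsection{Logarithmic porosity}
With $V=n\log\phi$, the system \eqref{eq:model} reads
\begin{equation}\label{eq:V}
 \partial_tV=-nu,\qquad A_Vu=\partial_z(e^V-1),\qquad\text{where}\quad A_Vw=-\nabla\cdot(e^V\nabla w)+e^{V/n}w .
\end{equation}
We set $\gamma=1-1/n$ and $F(s)=(1-e^{-\gamma s})/\gamma$, and define the energy
\[
 E(V)=\int_{\R^d}\tfrac12|\nabla V|^2+n(e^{V/n}-1)-F(V)\di x,\qquad V\in H^1\cap L^\infty .
\]

\subsection{Elliptic problem and local solutions}
Let $p=2d$. By \cite{Meyers}, there is $\epsilon_0\in(0,\frac14)$ such that solutions of $A_Vw=\nabla\cdot f+g$ satisfy the interior $W^{1,p}$ estimate on every ball on which the oscillation of $V$ is at most $4\epsilon_0$. Let $\cV$ be the open set of $V\in L^\infty$ whose distance from $C_0$ is less than $\epsilon_0$. For a Lipschitz function $\Phi$, let
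$[f]_\Phi=\sup_xe^{\Phi(x)}\|f\|_{L^p(B_1(x))}$.

\begin{lem}\label{lem:ell}
Let $V\in\cV$, $|\nabla\Phi|\leq\frac1{10}$ and $[f]_\Phi+[g]_\Phi<\infty$. Then $A_Vw=\nabla\cdot f+g$ has a unique weak solution with $w=O(e^{r/10})$, and
\[
 \|e^\Phi w\|_\infty+[\nabla w]_\Phi\leq C\bigl([f]_\Phi+[g]_\Phi\bigr),
\]
where $C$ is locally uniform with respect to $V\in\cV$.
\end{lem}

\begin{proof}
We have $V\leq1$ outside some ball $B_\varrho$. The map $\pi(x)=(1-\varrho/r)_+x$ is $1$-Lipschitz, is constant on $B_\varrho$ and moves points by at most $\varrho$. If $|\nabla\Psi|\leq\frac15$, then $|\nabla(\Psi\circ\pi)|^2\leq\frac12e^{-\gamma V}$. Testing with $e^{2\Psi\circ\pi}w$ therefore gives
\[
 \|e^\Psi w\|_2+\|e^\Psi\nabla w\|_2\leq C\bigl(\|e^\Psi f\|_2+\|e^\Psi g\|_2\bigr).
\]
The choice $\Psi=-r/5$ yields uniqueness. For compactly supported data, we apply the estimate to the $H^1$ solution with $\Psi=\Phi-|\cdot-x_0|/10$. The interior $W^{1,p}$ estimate and Morrey's inequality then give the asserted bound near $x_0$. General data are treated by exhaustion.
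\end{proof}

Let $u[V]$ be the bounded solution of the second equation in \eqref{eq:V}. The difference $v=u[V+\eta]-u[V]$ solves
\begin{equation}\label{eq:diff}
 A_{V+\eta}v=\nabla\cdot\bigl((e^{V+\eta}-e^V)(\nabla u[V]+e_d)\bigr)-(e^{(V+\eta)/n}-e^{V/n})u[V].
\end{equation}
We define its linearization $K_V\eta$ by
\begin{equation}\label{eq:K}
 A_VK_V\eta=\nabla\cdot\bigl(e^V\eta\,(\nabla u[V]+e_d)\bigr)-\tfrac1ne^{V/n}u[V]\,\eta .
\end{equation}
Lemma \ref{lem:ell} with $\Phi=0$ and $\Phi=az$ shows that $V\mapsto K_V$ is locally Lipschitz from $\cV$ to the bounded operators on $X$, and that for small $\|\eta\|_\infty$,
\begin{equation}\label{eq:quad}
 \|u[V+\eta]-u[V]-K_V\eta\|_X\leq C\|\eta\|_\infty\|\eta\|_X .
\end{equation}

\begin{prp}\label{prp:local}
For $V_0\in\cV\cap X_1$, \eqref{eq:V} has a unique maximal solution $V\in C^1([0,T_{\max});\cV\cap X_1)$ with $V(0)=V_0$. The energy $E(V)$ is constant. If $T_{\max}<\infty$, then $\|u\|_\infty$ is unbounded on $[0,T_{\max})$.
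\end{prp}

\begin{proof}
By \eqref{eq:diff}, Lemma \ref{lem:ell} and the $H^1$ estimate, $V\mapsto u[V]$ is locally Lipschitz from $\cV\cap X_1$ to $X_1\cap C_0$. Moreover, $\|u[V]\|_{X_1}\leq C\|V\|_{X_1}$ with $C$ locally uniform on $\cV$. The Picard--Lindel\"of theorem thus applies. If $T_{\max}<\infty$ and $u$ is bounded, then $V(t)$ converges in $L^\infty$ as $t\to T_{\max}$, and the limit lies in $\cV$ because $V(t)-V_0\in C_0$. By Gr\"onwall's inequality it also converges in $X_1$, which contradicts maximality. Finally, testing the elliptic equation with $1-e^{-V}$ gives $\int\nabla V\cdot\nabla u+(e^{V/n}-e^{-\gamma V})u=0$, that is, $\frac{\mathrm d}{\mathrm dt}E(V)=0$.
\end{proof}

\subsection{Solitary waves}
Let $c>n$ and $\omega=n/c$. A \emph{wave of speed $c$} is a smooth, positive, radial and nonincreasing solution of
\begin{equation}\label{eq:profile}
 -\Delta U-\tfrac12|\nabla U|^2+F(U)=\omega U,\qquad U\to0\quad\text{as }r\to\infty .
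\end{equation}
Differentiation gives $L\,\partial_jU=\omega\,\partial_jU$, where
\[
 L=e^{-U}A_U=-\Delta-\nabla U\cdot\nabla+e^{-\gamma U}.
\]
Hence $u[U]=U_z/\omega$, and $U(x-cte_d)$ solves \eqref{eq:V}.

Waves exist for every $c>n$. Indeed, for $\psi=e^{U/2}-1$, \eqref{eq:profile} becomes
\begin{equation}\label{eq:psi}
 -\Delta\psi=G(\psi),\qquad G(\psi)=\tfrac12(1+\psi)\bigl(\omega U-F(U)\bigr).
\end{equation}
Here $G(0)=0$, $G'(0)=\omega-1<0$ and $G(\psi)\sim\omega\psi\log\psi$ as $\psi\to\infty$. In particular, $G$ has subcritical growth and its primitive takes positive values. Under these conditions, \eqref{eq:psi} has a positive, radial, decreasing solution that decays exponentially; see \cite{BL} for $d\geq3$ and \cite{BGK} for $d=2$. Our results apply to every wave, so that uniqueness is not needed.

The following description of fast waves is proved in Appendix \ref{app:profile}.

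\begin{lem}\label{lem:profile}
There are constants $\beta,C,C_k>0$, depending only on $d$, $n$ and $k$, such that every wave with sufficiently small $\omega$ has a radius $R$ with the following properties.
\begin{enumerate}
\item[(i)] On $\R^d$, we have $\Delta U\geq-d\omega$, $\;0\leq\omega+U'/r\leq Ce^{-\beta U}$, and $|\nabla^kU|\leq C_k$ for $k\geq1$.
\item[(ii)] For $r\leq R$, we have $-U'\geq\omega r/C$ and $U\geq(R-r)/C$.
\item[(iii)] For $r\geq R$, we have $|\nabla^kU|\leq C_ke^{-(r-R)/C}$ for $k\geq0$.
\item[(iv)] As $\omega\to0$, $\;\omega R\to\sqrt{2/\gamma}$ and $U(0)=1/(\gamma\omega)+d+o(1)$.
\end{enumerate}
\end{lem}

\section{Analysis of the linearized problem}\label{sec:linear}

From now on, $U$ is a wave with small $\omega$, the weight in $X$ is $a=\sqrt\omega$, and $b\in(0,b_*)$ is fixed. In this section, functions may be complex-valued.

\subsection{Linearized operator}
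The linearization of \eqref{eq:V} about the wave is
\begin{equation}\label{eq:lin}
 \partial_t\eta=-nK_{U(\cdot-cte_d)}\eta .
\end{equation}
Its coefficient is continuous in $t$ in the operator norm of $X$. Passing to the moving frame, we obtain a locally bounded semigroup $S(t)\colon\eta(0)\mapsto\eta(t,\cdot+cte_d)$ on $X$. In the sense of distributions,
\[
 \partial_tS(t)\eta=c\,\cA S(t)\eta,\qquad \cA=\partial_z-\omega K_U .
\]
By \eqref{eq:K}, $\omega LK_U\eta=(\nabla U_z+\omega e_d)\cdot\nabla\eta+\gamma e^{-\gamma U}U_z\eta$ for smooth $\eta$. Comparison with the commutator of $\partial_z$ and $L$ shows that
\begin{equation}\label{eq:LA}
 L\cA=\partial_z(L-\omega).
\end{equation}
By translation invariance, $\cA$ vanishes on $\cT=\operatorname{span}\{\partial_1U,\ldots,\partial_dU\}$. The derivative of the energy at $U$ is
\[
 \ell(\eta)=\int\cE\eta\di x,\qquad \cE=-\Delta U+e^{U/n}-e^{-\gamma U}=A_U(1-e^{-U}).
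\]
This functional is continuous on $X$ and vanishes on $\cT$. Testing \eqref{eq:K} with $1-e^{-U}$ and using $LU_z=\omega U_z$, we find $\omega\ell(K_U\eta)=-\int\cE_z\eta$. Hence $\ell\circ S(t)=\ell$.

For $\Re\lambda>-a$, the inverse of $\partial_z-\lambda$ on $X$ is
\begin{equation}\label{eq:J}
 Jf=-\int_0^\infty e^{-\lambda s}f(\cdot+se_d)\di s .
\end{equation}

\subsection{Eigenvalue problem}
The next result excludes both eigenvalues and unwanted Jordan chains.

\begin{prp}\label{prp:spec}
There is $\omega_0=\omega_0(d,n,b)>0$ such that the following holds for every wave with $\omega\leq\omega_0$. Let $\Re\lambda\geq-b/c$ and $\theta\in\mathbb C^d$. Let $\eta$ and all its derivatives belong to $X$, and suppose that
\begin{equation}\label{eq:ev}
 (\partial_z-\lambda)L\eta=\omega\eta_z+\omega\,\theta\cdot\nabla U,\qquad \ell(\eta)=0 .
\end{equation}
Then $\eta\in\cT$.
\end{prp}

\begin{proof}
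Suppose that the claim fails along a sequence of waves with $\omega\to0$. We pass to subsequences without relabelling, and all constants are independent of the member of the sequence. Let
\begin{gather*}
 D=\omega^{-0.6},\qquad N=\omega^{-0.52},\qquad y_0=\omega^{-0.78},\qquad y_1=\tfrac14\sqrt{RD},\\
 Z=R-D,\qquad\sigma=\omega Z,\qquad\Lambda=\lambda Z,\qquad Y=\sqrt\omega\,y .
\end{gather*}
Lemma \ref{lem:profile}(iv) gives $\sigma\to\sqrt{2/\gamma}=n/b_*$. Thus $\liminf\Re\Lambda\geq-b/b_*>-1$, and we may assume $\Re\lambda\geq-1/Z$.

We write $\Mod$ for quantities that are $O(e^{\delta D})$ for every $\delta>0$, and $\Neg$ for those that are $O(e^{-\delta D})$ for some $\delta>0$. For functions, these bounds are uniform on the indicated sets. Powers of $\omega$, as well as $e^{aR}$, $R^N$ and $e^{\omega y_0^2}$, are $\Mod$. The quantity $e^{-\omega y_1^2}$ is $\Neg$, and $\Mod\cdot\Neg=\Neg$. Every nonnegative sequence has a subsequence that is $\Neg$ or whose reciprocal is $\Mod$. We may therefore assume that one of the following cases holds:
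\begin{enumerate}
\item[(A)] $1/\lambda=\Neg$, or $\lambda=\Mod$ and $\liminf\Re\lambda>0$;
\item[(B)] $\lambda=\Mod$, $\Re\lambda\to0$ and $|\Lambda|\to\infty$;
\item[(C)] $\Lambda\to\Lambda_0\in\mathbb C\setminus\{0\}$;
\item[(D)] $\Lambda\to\Lambda_0=0$.
\end{enumerate}
Let $\chi(y)\in[0,1]$ be a standard radial cut-off, equal to $1$ for $|y|\leq y_1$ and to $0$ for $|y|\geq2y_1$, and let
\[
 h(Y)=\chi(y)\eta(y,Z).
\]
Adding $\alpha\cdot\nabla U$ to $\eta$ preserves \eqref{eq:ev}, with $\theta$ replaced by $\theta-\lambda\alpha$. In cases (A)--(C), we choose $\alpha$ such that $\theta=0$. In case (D), we choose $\alpha$ such that
\begin{equation}\label{eq:norm}
 \int h\,e^{-|Y|^2/2}\di Y=0,\qquad\int Yh\,e^{-|Y|^2/2}\di Y=0 .
\end{equation}
This is possible because $\alpha\cdot\nabla U=(U'/r)(\alpha_\perp\cdot y+\alpha_dZ)$ on the plane $z=Z$, with $U'<0$ on the support of $\chi$.

With $\xi=J\eta$ and $\zeta=J(\theta\cdot\nabla U)$, the equation becomes
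\begin{equation}\label{eq:sys}
 L\eta=\omega\xi_z+\omega\zeta,\qquad\xi_z-\lambda\xi=\eta .
\end{equation}
We use the following identity twice. For real Lipschitz $\Phi$ and $f=e^\Phi v$,
\begin{equation}\label{eq:agmon}
 \Re\int_{z>Z}e^{2\Phi}\bar v\,Lv=\int_{z>Z}|\nabla f|^2+q_\Phi|f|^2+\int_{z=Z}e^{2\Phi}\bigl(\Re\bar vv_z+\tfrac12U_z|v|^2\bigr),
\end{equation}
where
\[
 q_\Phi=e^{-\gamma U}+\tfrac12\Delta U+\nabla U\cdot\nabla\Phi-|\nabla\Phi|^2 .
\]
On $\R^d$, the same identity holds without the boundary term. By Lemma \ref{lem:profile}, $\frac12\Delta U\geq-d\omega/2$ everywhere. For $r\leq R$ we have $\nabla U=-\varrho x$ with $\omega/C\leq\varrho\leq\omega$. For $r\geq R$ we have $q_\Phi\geq1/C$ wherever $|\nabla\Phi|=o(1)$.

\medskip\noindent\emph{Step 1: Reduction to a neighbourhood of the axis.}
Let
\[
 \Phi=az-\tfrac a2|z|-N\log\max\{|y|/y_0,1\},\qquad Q=\{|y|\leq y_0,\ -R/2\leq z\leq R\}.
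\]
Then $e^\Phi\nabla^k\eta\in L^2$ for all $k$, and we normalize by $\|e^\Phi\eta\|_2+|\theta|=1$. For $r\leq R$ and $|y|>y_0$,
\[
 q_\Phi\geq\varrho(N-aR/2)-C\omega-(N/y_0)^2\geq\omega N/C,
\]
since $aR\leq C\omega^{-0.5}$ and $(N/y_0)^2=\omega^{0.52}$. For $r\leq R$, $|y|\leq y_0$ and $z\leq-R/2$, we have $q_\Phi\geq\varrho aR/2-C\omega$. Consequently $q_\Phi\geq\sqrt\omega/C$ outside $Q$, while $q_\Phi\geq-C$ on $Q$.

Let $f=e^\Phi\eta$. Since $\Phi_z\geq a/2$, the operator $J$ has norm at most $4/a$ on $L^2(e^{2\Phi}\mathrm dx)$. In particular, $\|e^\Phi\zeta\|_2\leq\Mod\,|\theta|$. As $\omega^2/a^2=\omega$, we also obtain
\[
 \Bigl|\omega\int e^{2\Phi}\bar\eta\,\xi_z\Bigr|=\Bigl|\omega\int e^\Phi\xi\,(\bar f_z+\Phi_z\bar f)\Bigr|\leq\tfrac12\|\nabla f\|_2^2+C\omega\|f\|_2^2 .
\]
Now \eqref{eq:sys} and \eqref{eq:agmon} give $\|f\|_{H^1}\leq\Mod\,(\|\eta\|_{L^2(Q)}+|\theta|)$. To reach a contradiction, it thus suffices to show that
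\begin{equation}\label{eq:goal}
 \|\eta\|_{L^2(Q)}+|\theta|=\Neg .
\end{equation}

The coefficients of $L$ are bounded together with all their derivatives, and $L\eta=\omega J\eta_z+\omega\zeta$. Interior elliptic estimates show by induction that $\|e^\Phi\nabla^k\eta\|_2=\Mod$ for each $k$. By Sobolev embedding,
\begin{equation}\label{eq:point}
 |\nabla^k\eta|\leq\Mod\,e^{-\Phi}\leq\Mod\,\exp\bigl(\omega^{0.4}(r-R)_+\bigr).
\end{equation}
For $|y|\leq R$ and $z\geq0$, the first bound gives $|\nabla^k\eta|\leq\Mod\,e^{-az/2}$.

\medskip\noindent\emph{Step 2: The interior of the wave.}
Let $\cO=-\Delta+\omega x\cdot\nabla$ and $R'=R-D/8$. By Lemma \ref{lem:profile} and interpolation, the coefficients of $L-\cO$ and all their derivatives are $\Neg$ on $B_{R'}$. Let
\[
 W=\eta_z-\lambda\eta .
\]
We have $\partial_j\cO=(\cO+\omega)\partial_j$ and $\cO(\theta\cdot x)=\omega\,\theta\cdot x$. Hence \eqref{eq:ev} shows that $\cO(W+\omega\,\theta\cdot x)$ and its gradient are $(1+|\lambda|)\Neg$ on $B_{R'}$. Each function $g=\partial_j(W+\omega\,\theta\cdot x)$ therefore satisfies
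\[
 (\cO+\omega)g=(1+|\lambda|)\Neg,\qquad g=(1+|\lambda|)\Mod\qquad\text{on }B_{R'} .
\]
The function $\exp(\omega(r^2-R'^2)/(2d))$ is a supersolution for $\cO+\omega$. It equals $1$ on $\partial B_{R'}$ and is $\Neg$ on $B_{R-D/4}$. With $W_0=W(0)$, the maximum principle yields
\begin{equation}\label{eq:W}
 W=W_0-\omega\,\theta\cdot x+(1+|\lambda|)\Neg\qquad\text{in }C^1(B_{R-D/4}).
\end{equation}
This ball contains the cylinder $\{|y|\leq2y_1,\ |z|\leq Z+D/2\}$. For $|y|\leq2y_1$ and $|z|\leq Z$,
\begin{equation}\label{eq:transport}
 \eta(y,z)=e^{\lambda(z-Z)}\eta(y,Z)-\int_z^Ze^{\lambda(z-s)}W(y,s)\di s,
\end{equation}
and the exponentials here are bounded by $e^2$.

Next we use $\ell(\eta)=0$. On $B_{R'}$ we have $U=U(0)-\omega r^2/2+\Neg$, and hence $e^{-U(0)/n}\cE=e^{-\omega r^2/(2n)}+\Neg$. Outside $B_{R'}$, Lemma \ref{lem:profile} gives $e^{-U(0)/n}|\cE|\leq\Neg\,e^{-(r-R)_+/C}$. The Gaussian is $\Neg$ where $|y|\geq y_1$ or $|z|\geq Z$. With \eqref{eq:point}, we conclude that
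\begin{equation}\label{eq:constraint}
 \int_{|z|\leq Z}\chi\eta\,e^{-\omega r^2/(2n)}\di x=\Neg .
\end{equation}

\medskip\noindent\emph{Step 3: The front of the wave.}
Fix a small $\nu\in(0,1/n]$. For functions on the plane $z=Z$, let $\|g\|^2=\int|g|^2e^{-\nu|Y|^2/2}\di Y$. Let $\|\cdot\|_+$ be the $L^2$ norm on $\{z>Z\}$ with respect to $\mathrm dY\,\mathrm dz$. We set
\begin{gather*}
 \Phi_1=|z-R|/D-\nu\omega|y|^2/4,\qquad f_1=e^{\Phi_1}\chi\eta,\\
 \Theta=(\sqrt\omega Z\theta_\perp,\ \omega Z^2\theta_d),\qquad \kappa=\min\{\|\chi\eta_z\|,\|\chi W\|\},
\end{gather*}
and claim that
\begin{equation}\label{eq:front}
 \|f_1\|_+^2\leq CD\bigl(\|h\|^2+\kappa\|h\|+|\Theta|^2\bigr)+\Neg .
\end{equation}
The left-hand side is finite because $1/D=o(a)$. For $z>Z$ and $r\leq R$,
\[
 q_{\Phi_1}\geq\varrho\bigl(z/D+\nu\omega|y|^2/2\bigr)-D^{-2}-\nu^2\omega^2|y|^2/4-C\omega\geq1/(CD),
\]
provided that $\nu$ is small. Since $|\nabla\Phi_1|=o(1)$ for $|y|\leq2y_1$, this lower bound holds on the whole support of $f_1$.

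For $Z\leq z\leq s$, we have $\Phi_1(y,z)-\Phi_1(y,s)\leq2-(s-z)/D$. Thus \eqref{eq:J} gives
\begin{equation}\label{eq:xi}
 \|e^{\Phi_1}\chi\xi\|_+\leq CD\|f_1\|_+,\qquad\|\chi\xi\|\leq C\sqrt D\,\|f_1\|_+ .
\end{equation}
For $z\geq Z$, Lemma \ref{lem:profile} gives $|\theta\cdot\nabla U|\leq C(|\theta_d|+\omega|y||\theta_\perp|)e^{-(z-R)_+/C}$, and therefore
\begin{equation}\label{eq:zeta}
 |\zeta|\leq C\omega D\,|\Theta|\,(1+|Y|)\,e^{-(z-R)_+/C}.
\end{equation}

We apply \eqref{eq:agmon} with $v=\chi\eta$ and $\Phi_1$. The commutator $[L,\chi]\eta$ is supported in $|y|\geq y_1$ and contributes $\Neg$. Since $\eta_z=\lambda\eta+W$ and $\Re\lambda\geq-1$, the boundary term is bounded from below by $-C(\|h\|^2+\kappa\|h\|)$. We integrate the term with $\xi_z$ by parts as in Step 1. By \eqref{eq:xi} and \eqref{eq:zeta},
\begin{multline*}
 \frac{\|f_1\|_+^2}{CD}\leq C(\omega^2D^2+\omega)\|f_1\|_+^2+C\bigl(\omega\sqrt D\,\|h\|+\omega^2D^{3/2}|\Theta|\bigr)\|f_1\|_+\\
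 +C\bigl(\|h\|^2+\kappa\|h\|\bigr)+\Neg .
\end{multline*}
Since $\omega^2D^3\to0$, this implies \eqref{eq:front}.

\medskip\noindent\emph{Step 4: Case {\rm(A)}.}
Here $\theta=0$. By \eqref{eq:W}, the function $g=\eta+W_0/\lambda$ satisfies $g_z-\lambda g=(1+|\lambda|)\Neg$ on the cylinder of Step 2, and $g,g_z=\Mod$. It follows that $g=\Neg$ for $|y|\leq2y_1$, $|z|\leq Z$. This is immediate if $1/\lambda=\Neg$, and otherwise we integrate downwards from $z=Z+D/2$. Now \eqref{eq:constraint} gives $W_0/\lambda=\Neg$, so that $\eta=\Neg$ on the same set. In particular $\|h\|=\Neg$, while $\kappa=\Mod$. Then \eqref{eq:front} gives $\|f_1\|_+=\Neg$. Since $e^{-\Phi_1}=\Mod$ and $\chi=1$ on $Q\cap\{z>Z\}$, we obtain \eqref{eq:goal}.

\medskip\noindent\emph{Step 5: The reduced problem.}
In the remaining cases, $\lambda=\Mod$ and $\Re\lambda\to0$. Let
\[
 w=ZW_0,\qquad\mu=\Lambda(1-\lambda/\sigma),\qquad M=\|h\|+\frac{|w|}{1+|\Lambda|}+|\Theta| .
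\]
Then $\Re\mu\geq-2$ and $|\mu|\geq|\Lambda|(1+|\lambda|)/C$. By \eqref{eq:W}, $\kappa\leq C(1+|\lambda|)M+\Neg$, and so
\begin{equation}\label{eq:f1}
 \|f_1\|_+\leq C\sqrt D\,(1+|\lambda|)M+\Neg .
\end{equation}
If $M=\Neg$, then \eqref{eq:goal} follows from \eqref{eq:W}, \eqref{eq:transport} and \eqref{eq:f1}. We may therefore assume $1/M=\Mod$, so that every $\Neg$ quantity is $o(M)$.

By \eqref{eq:sys}, $(L-\omega)\eta=\omega(\lambda\xi+\zeta)$. We evaluate this identity on the plane $z=Z$ for $|y|\leq2y_1$, where $\eta_z=\lambda\eta+W$ and $\eta_{zz}=\lambda\eta_z-\omega\theta_d+\Neg$. With $\cN=-\Delta_Y+Y\cdot\nabla_Y$, this gives
\[
 (\cN-1)\eta+(1-\lambda/\sigma)(\Lambda\eta+ZW)=\lambda\xi+\zeta-\theta_d+\Neg .
\]
We multiply by $\chi$ and insert \eqref{eq:W}. Terms supported in $|y|\geq y_1$ have norm $\Neg$. Hence
\begin{equation}\label{eq:red1}
 (\cN-1)h+(1-\lambda/\sigma)\bigl(\Lambda h+w-\Theta_d-\Theta_\perp\cdot Y\bigr)=\rho,
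\end{equation}
where by \eqref{eq:xi}, \eqref{eq:zeta} and \eqref{eq:f1},
\begin{equation}\label{eq:rho}
 \|\rho\|\leq C\omega D(1+|\mu|)M+\Neg=o(1)\,(1+|\mu|)M .
\end{equation}

Let $\langle\cdot\rangle$ be the mean with respect to $e^{-|Y|^2/(2n)}\mathrm dY$, so that $|\langle g\rangle|\leq C\|g\|$. Let $\mathbb E$ be the mean over $\tau\in[-1,1]$ with respect to $e^{-\omega Z^2\tau^2/(2n)}\mathrm d\tau$, which concentrates at $\tau=0$. Inserting \eqref{eq:W} and \eqref{eq:transport} into \eqref{eq:constraint}, we obtain
\begin{equation}\label{eq:red2}
 \mathbb E\bigl[e^{\Lambda(\tau-1)}\bigr]\langle h\rangle=\mathbb E\int_\tau^1e^{\Lambda(\tau-t)}(w-\Theta_dt)\di t+\Neg .
\end{equation}

We also need an estimate for $\cN$. In the inner product of $\|\cdot\|$,
\[
 \Re(\cN g,g)=\|\nabla g\|^2+\tfrac{1-\nu}2\bigl(\nu\|Yg\|^2-(d-1)\|g\|^2\bigr),\qquad|\Im(\cN g,g)|\leq\|\nabla g\|\,\|Yg\| .
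\]
Since $\Re\mu\geq-2$, it follows that
\begin{equation}\label{eq:sector}
 \|\nabla g\|+\|Yg\|+|\mu|\,\|g\|\leq C\bigl(\|(\cN+\mu)g\|+\|g\|\bigr).
\end{equation}

\medskip\noindent\emph{Step 6: Case {\rm(B)}.}
Here $\Theta=0$ and $|\mu|\to\infty$. For $\tilde h=h+w/\Lambda$, equation \eqref{eq:red2} reads $w/\Lambda=\mathbb E[e^{\Lambda(\tau-1)}]\langle\tilde h\rangle+\Neg$. Thus $M\leq C\|\tilde h\|$. Equation \eqref{eq:red1} reads $(\cN+\mu)\tilde h=h+\rho$. By \eqref{eq:rho} and \eqref{eq:sector}, $|\mu|\|\tilde h\|=o(|\mu|)\|\tilde h\|$, which is impossible.

\medskip\noindent\emph{Step 7: Cases {\rm(C)} and {\rm(D)}.}
We divide $(h,w,\Theta)$ by $M$. By \eqref{eq:red1} and \eqref{eq:sector}, $\|\nabla h\|+\|Yh\|$ is then bounded, so that a subsequence of $h$ converges in $\|\cdot\|$. We obtain a \emph{nonzero} limit, again denoted by $(h,w,\Theta)$, which satisfies
\[
 (\cN-1+\Lambda_0)h+w-\Theta_d-\Theta_\perp\cdot Y=0,\qquad e^{-\Lambda_0}\langle h\rangle=\int_0^1e^{-\Lambda_0t}(w-\Theta_dt)\di t .
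\]
Since $\nu<1$, we may expand $h$ in Hermite polynomials in $L^2(e^{-|Y|^2/2}\mathrm dY)$. Those of degree $k$ are eigenfunctions of $\cN$ with eigenvalue $k$. As $\Re\Lambda_0>-1$, the components of degree $k\geq2$ vanish, and $h=h_0+h_1\cdot Y$.

In case (D), \eqref{eq:norm} gives $h=0$. The first equation then gives $\Theta_\perp=0$ and $w=\Theta_d$, and the second gives $w=\Theta_d/2$. So the limit is zero, a contradiction.

In case (C), $\Theta=0$. The first equation gives $h_1=0$ and $w=(1-\Lambda_0)h_0$, so that $h_0\neq0$. The second equation then states that $\Lambda_0$ solves \eqref{eq:char}. Write $\Lambda_0=s+it$ with $s>-1$. Then
\[
 e^{-s}\sin t=t,\qquad e^{-s}\cos t=1-s,
\]
and in particular $|t|<e<\pi$. If $t\neq0$, then $e^{-s}=t/\sin t>1$ gives $s<0$, whereas $1-s=t\cot t<1$ gives $s>0$. Hence $t=0$, and then $s=0$. This contradicts $\Lambda_0\neq0$ and completes the proof.
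\end{proof}

\subsection{Linear stability}
We now pass from the eigenvalue problem to the evolution.

\begin{thm}\label{th:linear}
Let $d\geq2$, $n>1$ and $0<b<b_*$. There is $c_*=c_*(d,n,b)$ such that for every wave $U$ of speed $c\geq c_*$, the following statements hold with $a=\sqrt{n/c}$.
\begin{enumerate}
\item[(i)] There is a smooth curve of waves $U_s$ with speeds $c_s$, defined for small $|s|$, such that $U_0=U$ and $E(U_s)=E(U)+s$. The map $(s,x_0)\mapsto U_s(\cdot+x_0)$ is $C^2$ with values in $X_1$.
\item[(ii)] Let $\dot U=\partial_sU_s|_{s=0}$. There are a bounded projection $\Pi$ of $X$ onto $\cT\oplus\operatorname{span}\{\dot U\}$ that commutes with $S(t)$, and constants $C$ and $b'>b$, such that
\[
 \|S(t)(1-\Pi)\eta\|_X\leq Ce^{-b't}\|\eta\|_X\qquad\text{for all }\eta\in X,\ t\geq0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
(i) Let $H^k_*$ be the space of radial functions whose derivatives up to order $k$ lie in $L^2(e^{4ar}\mathrm dx)$, and fix $k>d+2$. The map
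\[
 (U,\omega)\mapsto\bigl(-\Delta U-\tfrac12|\nabla U|^2+F(U)-\omega U,\ E(U)\bigr)
\]
is smooth from $H^{k+2}_*\times\R$ to $H^k_*\times\R$. Its derivative at the wave is $(\eta,\tilde\omega)\mapsto((L-\omega)\eta-\tilde\omega U,\ell(\eta))$. This is a compact perturbation of the isomorphism $(\eta,\tilde\omega)\mapsto((1-\omega-\Delta)\eta,\tilde\omega)$. An element of its kernel satisfies \eqref{eq:ev} with $\lambda=0$ and $\theta=\tilde\omega e_d/\omega$. By Proposition \ref{prp:spec}, $\eta\in\cT$. Since $\eta$ is radial, $\eta=0$, and then $\tilde\omega=0$. The inverse function theorem yields the curve. As $F(v)<\omega v$ for $v<0$, the function $U_s$ has no negative minimum, and it is positive by the strong maximum principle. Positive solutions of \eqref{eq:psi} that vanish at infinity are radially decreasing because $G'(0)<0$ \cite{GNN}. So each $U_s$ is a wave.

(ii) At $V=0$ we have $K_0=\partial_z(1-\Delta)^{-1}$, whose norm on $X$ is bounded independently of $a$. The function $(K_U-K_0)\eta$ solves an equation as in Lemma \ref{lem:ell} whose data contain exponentially decaying factors. That lemma, with $\Phi=az+ar$, and the Arzel\`a--Ascoli theorem show that $K_U-K_0$ is compact on $X$. By Duhamel's formula, the solution operator of \eqref{eq:lin} differs from $e^{-ntK_0}$ by a compact operator. Translation by $cte_d$ multiplies the norm of $X$ by $e^{-act}$. The essential spectral radius of $S(1)$ is therefore at most $e^{-ac+Cn}$. Since $ac=\sqrt{nc}$, this is less than $e^{-b}$ for large $c$.

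Let $\Pi$ be the spectral projection of $S(1)$ for the part of its spectrum of modulus at least $e^{-b}$. Its range $X_c$ is finite-dimensional, $\Pi$ commutes with $S(t)$, and the decay estimate holds. It remains to identify $X_c$. On this space, $S(t)$ is continuous in $t$ and equals $e^{ct\cA}$, and the eigenvalues of $\cA$ satisfy $\Re\lambda\geq-b/c$. Differentiating $n\,u[U_s]=c_s\partial_zU_s$ with respect to $s$ gives $\cA\dot U\in\cT$. Hence $\cT$ and $\dot U$ lie in $X_c$. Moreover, $\ell(\dot U)=1$.

Suppose that the invariant space $X_c\cap\ker\ell$ is larger than $\cT$. Then $\cA$ has an eigenvector in the quotient by $\cT$. That is, $(\cA-\lambda)\eta=\theta\cdot\nabla U$ for some $\eta\notin\cT$ with $\ell(\eta)=0$. We have $\eta=J(\omega K_U\eta+\theta\cdot\nabla U)$. By elliptic regularity, $K_U$ gains one derivative in the norm $[\cdot]_{az}$, so that all derivatives of $\eta$ lie in $X$. By \eqref{eq:LA}, $\eta$ satisfies \eqref{eq:ev}. This contradicts Proposition \ref{prp:spec}.
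\end{proof}

\section{Analysis of the nonlinear problem}\label{sec:nonlinear}

In this section, $d\in\{2,3\}$ and $U$ is a fixed wave as in Theorem \ref{th:linear}. Constants may depend on $U$, and all estimates are uniform for small $|s|$. We cannot simply use \eqref{eq:quad}, since neither the energy nor the norm of $X$ keeps the perturbation small in $L^\infty$ far behind the wave.

\subsection{Pressure estimates}
With $\ell_s$ the derivative of $E$ at $U_s$, the relative energy $\cR_s(\eta)=E(U_s+\eta)-E(U_s)-\ell_s(\eta)$ equals
\[
 \int\tfrac12|\nabla\eta|^2+ne^{U_s/n}\bigl(e^{\eta/n}-1-\eta/n\bigr)+\tfrac1\gamma e^{-\gamma U_s}\bigl(e^{-\gamma\eta}-1+\gamma\eta\bigr)\di x .
\]
Consequently, with $C$ independent of $\|\eta\|_\infty$,
\begin{equation}\label{eq:coercive}
 \|\eta\|_{H^1}^2+\|e^{-\gamma\eta/2}-1\|_2^2\leq C\cR_s(\eta).
\end{equation}
The following bound requires no pointwise control of the coefficients. It is proved in Appendix \ref{app:wake}, and it is the only place where $d\leq3$ is used.

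\begin{lem}\label{lem:wake}
Let $\delta\in(0,1]$, $\Sigma=\{|z-z_0|<\delta\}$ and $V\in\cV\cap X_1$ with $\|V\|_{H^1(\Sigma)}\leq1$. Then $u=u[V]$ satisfies
\[
 |u|\leq3\delta+C_\delta\|u\|_{H^1(\Sigma)}\qquad\text{for }|z-z_0|\leq\delta/2,
\]
where $C_\delta$ depends only on $\delta$, $d$ and $n$.
\end{lem}

\begin{lem}\label{lem:rem}
Let $V=U_s+\eta\in\cV\cap X_1$. As $\cR_s(\eta)+\|\eta\|_X\to0$,
\[
 \|u[V]-u[U_s]\|_\infty=o(1),\qquad\|u[V]-u[U_s]-K_{U_s}\eta\|_X=o(1)\,\|\eta\|_X .
\]
\end{lem}

\begin{proof}
We omit the index $s$ and write $\bar u=u[U]$, $v=u[V]-\bar u$ and $M=\|v\|_\infty$. We test the equation for $u[V]$ with $e^{U-V}v$ and the equation for $\bar u$ with $v$. Subtraction gives
\[
 \int e^U\bigl(|\nabla v|^2+e^{-\gamma V}v^2\bigr)=\int e^Uv\bigl[\nabla\eta\cdot(\nabla v+\nabla\bar u+e_d)-(e^{-\gamma V}-e^{-\gamma U})\bar u\bigr].
\]
Let $g=e^{-\gamma\eta/2}$ and $I=\|\nabla v\|_2+\|gv\|_2$. By \eqref{eq:coercive}, $\|v\|_2\leq I+CM\cR^{1/2}$. Using $|g^2-1|=|g-1|(g+1)$, we obtain $I^2\leq C(1+M)\cR^{1/2}(I+M\cR^{1/2})$, and hence
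\begin{equation}\label{eq:vH1}
 \|v\|_{H^1}\leq C(1+M)\cR^{1/2}.
\end{equation}
Fix $\delta\in(0,1]$, and then $z_0<0$ with $|z_0|$ so large that $U$ and $\bar u$ are sufficiently small on $\{z<z_0+1\}$, in $H^1$ and in $L^\infty$. For small $\cR$, Lemma \ref{lem:wake} gives
\[
 |v|\leq4\delta+C_\delta\|v\|_{H^1}\qquad\text{for }z\leq z_0 .
\]
For $z\geq z_0-2$ we have $|\eta|\leq Ce^{a|z_0|}\|\eta\|_X\leq1$ if $\|\eta\|_X$ is small. The local boundedness estimate \cite[Thm.~8.17]{GT}, applied to \eqref{eq:diff}, gives
\[
 |v|\leq C\bigl(\|v\|_2+e^{a|z_0|}\|\eta\|_X\bigr)\qquad\text{for }z\geq z_0 .
\]
With \eqref{eq:vH1}, we find $M\leq4\delta+o(1)(1+M)$. Since $\delta$ is arbitrary, $M=o(1)$.

For the second claim, let $\eta\neq0$, fix a small $\delta>0$, and define $z_1$ by $e^{az_1}=\|\eta\|_X/\delta$. Let $\eta_1=\eta\mathbf 1_{\{z>z_1\}}$, $\eta_2=\eta-\eta_1$ and $u_1=u[U+\eta_1]$. Since $\|\eta_1\|_\infty\leq\delta$, \eqref{eq:quad} gives
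\[
 \|u_1-\bar u-K_U\eta_1\|_X\leq C\delta\|\eta\|_X .
\]
By Lemma \ref{lem:ell} and interpolation between $L^2$ and $L^\infty$ on unit balls,
\[
 \|K_U\eta_2\|_X\leq C[\eta_2]_{az}\leq C(\|\eta\|_2/\delta)^{2/p}\|\eta\|_X,\qquad\|u_1-\bar u\|_\infty\leq C[\eta_1]_0\leq C\|\eta\|_2^{2/p}.
\]
In particular, $v_1=u[V]-u_1$ satisfies $\|v_1\|_\infty=o(1)$. It solves $A_{U+\eta_1}v_1=0$ for $z>z_1$. Let $\chi(z)$ be a cut-off equal to $0$ for $z\leq z_1+1$ and to $1$ for $z\geq z_1+2$. Then $\chi v_1$ solves an equation as in Lemma \ref{lem:ell}. Its data are supported in the strip between these planes, and by the interior estimate their local $L^p$ norms are at most $C\|v_1\|_\infty$. Hence
\[
 \|v_1\|_X\leq Ce^{az_1}\|v_1\|_\infty=o(1)\,\|\eta\|_X/\delta .
\]
Altogether, $\|v-K_U\eta\|_X\leq(C\delta+o(1))\|\eta\|_X$ for each fixed $\delta$, with $C$ independent of $\delta$.
\end{proof}

\subsection{Asymptotic stability}
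We can now prove the main result.

\begin{thm}\label{th:main}
Let $d\in\{2,3\}$, $n>1$, $m=1$ and $0<b<\sqrt{n(n-1)/2}$. Let $U$ be a wave of speed $c\geq c_*(d,n,b)$, and let $a=\sqrt{n/c}$. There are $\epsilon_1,C>0$ such that the following statements hold for every initial porosity $\phi_0$ for which $\eta_0=n\log\phi_0-U$ satisfies
\[
 \epsilon=\|\eta_0\|_{H^1}+\|\eta_0\|_\infty+\|e^{az}\eta_0\|_\infty\leq\epsilon_1 .
\]
\begin{enumerate}
\item[(i)] The solution $(\phi,u)$ of \eqref{eq:model} given by Proposition \ref{prp:local} exists for all $t\geq0$, and $u$ is bounded on $[0,\infty)\times\R^d$.
\item[(ii)] There are a wave $U_+$ of speed $c_+$ and $x_+\in\R^d$, with $|c_+-c|+|x_+|+\|U_+-U\|_{X_1}\leq C\epsilon$, such that
\begin{align*}
 \eta_+(t)&=n\log\phi(t,\cdot+x_++c_+te_d)-U_+,\\
 v_+(t)&=u(t,\cdot+x_++c_+te_d)-u[U_+]
\end{align*}
satisfy, for all $t\geq0$,
\[
 \|e^{az}\eta_+(t)\|_\infty+\|e^{az}v_+(t)\|_\infty\leq C\epsilon\,e^{-bt},\qquad\|\eta_+(t)\|_{H^1}\leq C\sqrt\epsilon .
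\]
\end{enumerate}
\end{thm}

\begin{proof}
Let $V=n\log\phi$. We call $(s,x_0,\eta)$ a decomposition at time $t$ if $V(t,\cdot+x_0)=U_s+\eta$. By conservation of energy, every decomposition satisfies
\begin{equation}\label{eq:Rbound}
 \cR_s(\eta)=E(V(0))-E(U)-s-\ell_s(\eta)\leq C\bigl(\epsilon+|s|+\|\eta\|_X\bigr).
\end{equation}
By Theorem \ref{th:linear}, we can fix $T>0$ such that $S(T)(1-\Pi)$ has norm at most $\frac12e^{-bT}$.

Suppose that the solution exists up to time $t_0$, and that it has there a decomposition $(s,x_0,\eta)$ with $\epsilon+|s|+\|\eta\|_X\leq\delta$. Below, $o(1)$ refers to $\delta\to0$. For $0\leq t\leq T$, let
\[
 \tilde\eta(t)=V(t_0+t,\cdot+x_0)-U_s(\cdot-c_ste_d).
\]
Translation by $c_ste_d$ changes the norm of $X$ by a bounded factor. As long as $\|\tilde\eta\|_X\leq\sqrt\delta$, we can therefore apply \eqref{eq:Rbound} and Lemma \ref{lem:rem}. They show that $u$ is bounded by a constant. Together with the continuity of $V\mapsto K_V$, they also give
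\[
 \bigl\|\partial_t\tilde\eta+nK_{U(\cdot-cte_d)}\tilde\eta\bigr\|_X=o(1)\,\|\tilde\eta\|_X .
\]
By Gr\"onwall's inequality, $\|\tilde\eta(t)\|_X\leq C\|\eta\|_X\leq C\delta$. For small $\delta$, a continuity argument and Proposition \ref{prp:local} show that the solution exists, with these bounds, up to time $t_0+T$. Duhamel's formula then gives
\[
 \|\tilde\eta(T,\cdot+cTe_d)-S(T)\eta\|_X=o(1)\,\|\eta\|_X .
\]

We write $S(T)\Pi\eta=\alpha\cdot\nabla U+\alpha_0\dot U$, where $|\alpha|+|\alpha_0|\leq C\|\eta\|_X$, and set $x_1=(c_s-c)Te_d=o(1)$. By Taylor expansion in $X$,
\[
 U_s(\cdot-x_1)+S(T)\Pi\eta=U_{s+\alpha_0}(\cdot-x_1+\alpha)+o(1)\,\|\eta\|_X .
\]
Hence $V(t_0+T,\cdot+x_0+cTe_d)$ differs from $U_{s+\alpha_0}(\cdot-x_1+\alpha)$ by at most $(\frac12e^{-bT}+o(1))\|\eta\|_X$ in $X$. Translation by $x_1-\alpha$ changes this norm by a factor $1+o(1)$. For a fixed small $\delta$, we thus obtain a decomposition $(s',x_0',\eta')$ at time $t_0+T$ with
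\[
 \|\eta'\|_X\leq e^{-bT}\|\eta\|_X,\qquad|s'-s|+|x_0'-x_0-c_sTe_d|\leq C\|\eta\|_X .
\]

Starting from $(0,0,\eta_0)$, we iterate this step. It yields decompositions $(s_k,x^k,\eta_k)$ at the times $kT$, with $\|\eta_k\|_X\leq\epsilon e^{-bkT}$ and $|s_k|\leq C\epsilon$. If $\epsilon_1$ is small, the hypothesis of the step holds for every $k$, which proves (i). By summation, $s_k$ converges to some $s_+$. Let $U_+=U_{s_+}$ and $c_+=c_{s_+}$. Then $x^k-c_+kTe_d$ converges to some $x_+$, and
\[
 |s_k-s_+|+|x^k-c_+kTe_d-x_+|\leq C\epsilon e^{-bkT}.
\]
Together with the bound for $\tilde\eta$ on each step, this gives $\|\eta_+(t)\|_X\leq C\epsilon e^{-bt}$. The $H^1$ bound follows from \eqref{eq:coercive} and \eqref{eq:Rbound}, and the bound for $v_+$ from Lemma \ref{lem:rem}.
\end{proof}

\appendix

\section{Estimates for the wave profile}\label{app:profile}

\begin{proof}[Proof of Lemma \ref{lem:profile}]
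Let $g=\Delta U+d\omega$ and $\rho=\omega+U'/r$. Then
\[
 \rho(r)=\int_0^1g(sr)s^{d-1}\di s,\qquad U''+\omega=g-(d-1)\rho .
\]
By \eqref{eq:psi} and interior estimates, $\nabla U$ and $\Delta U$ vanish at infinity. So $g$ is bounded and tends to $d\omega$. Differentiating \eqref{eq:profile}, we find $(e^Ug)'=e^UU'(e^{-\gamma U}+(d-1)\rho)$, and hence
\[
 g=e^{-U}\bigl(d\omega+n(e^{U/n}-1)\bigr)+(d-1)e^{-U}\int_r^\infty(-U')e^U\rho\di r'.
\]
The first term is positive and at most $(d+n)e^{-\gamma U}$. The second is a positivity-preserving linear operator applied to $g$. Let $\beta=\min\{\gamma,1/(2d)\}$. If $|g|\leq e^{-\beta U}$, then $|\rho|\leq e^{-\beta U}/d$ because $U$ is nonincreasing, and the second term is at most
\[
 \frac{d-1}{d(1-\beta)}e^{-\beta U}\leq\frac{2d-2}{2d-1}e^{-\beta U}
\]
in absolute value. The operator is thus a contraction for the norm $\|e^{\beta U}g\|_\infty$. Its Neumann series shows that $g$ and $\rho$ are positive and at most $Ce^{-\beta U}$.

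We rewrite \eqref{eq:profile} as
\begin{equation}\label{eq:first}
 \tfrac12U'^2=F(U)-\omega U+d\omega-g .
\end{equation}
This gives $|U'|\leq C$. The higher derivatives are bounded by interior estimates for $L\partial_jU=\omega\partial_jU$. This proves (i).

Since $\Delta U(0)\leq0$, we have $F(U(0))\leq\omega U(0)$, and so $U(0)\geq1/(2\gamma\omega)$ for small $\omega$. Now \eqref{eq:first} at $r=0$ gives the second part of (iv). Choose a constant $U_*>0$ such that $F(U)-g\geq3/(4\gamma)$ wherever $U\geq U_*$. By \eqref{eq:first}, $-U'\geq1$ wherever $U_*\leq U\leq1/(4\gamma\omega)$. Define $R_0<R$ by $U(R_0)=1/(4\gamma\omega)$ and $U(R)=U_*$. On $[0,R_0]$ we have $\rho\leq\omega/2$, that is, $-U'\geq\omega r/2$. Hence $R_0\leq C/\omega$, and also $R-R_0\leq C/\omega$. Moreover, $1\leq-U'(R)\leq\omega R$. These facts imply (ii).

For $r\geq R$, we have $U\leq U_*$, and \eqref{eq:psi} gives $\Delta\psi\geq\psi/C$ for small $\omega$. Comparison with an exponential gives (iii) for $k=0$, and interior estimates give it for all $k$. Finally, at $r=R-\omega^{-1/2}$, the value of $U$ is comparable to $\omega^{-1/2}$. At this radius, $\omega r+U'\to0$ by (i), and $\frac12U'^2\to1/\gamma$ by \eqref{eq:first}. This proves the first part of (iv).
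\end{proof}

\section{A pressure bound behind the wave}\label{app:wake}

\begin{proof}[Proof of Lemma \ref{lem:wake}]
We use De Giorgi's iteration, with cut-off functions that vary only on selected planes, in the spirit of \cite{BS}. Constants depend only on $\delta$, $d$ and $n$. We may assume $z_0=0$. By the symmetry $(z,u)\mapsto(-z,-u)$, it suffices to bound $u$ from above.

Call $z\in(-\delta,\delta)$ \emph{good} if $\|V(\cdot,z)\|^2_{H^1(\R^{d-1})}\leq8/\delta$. The remaining values have measure at most $\delta/8$. Since $d-1\leq2$, Trudinger's inequality \cite[Sec.~7.8]{GT} gives $\int_Pe^{6|V|}\di y\leq C$ for good $z$ and every unit cube $P\subset\R^{d-1}$. For $g\geq0$, let
\[
 \mathsf e_z(g)=\int_{\R^{d-1}}e^V|\nabla g|^2+e^{V/n}g^2\di y .
\]
On a good plane, H\"older's inequality and the embedding $W^{1,3/2}(P)\subset L^6(P)$ bound $\|g\|_{L^6(P)}^2$ by $C$ times the contribution of $P$ to $\mathsf e_z(g)$. Using H\"older's inequality again and summing over $P$, we obtain for good $z$
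\begin{equation}\label{eq:slice}
 \int e^Vg^3\di y\leq C\,\mathsf e_z(g)^{3/2},\qquad\int e^Vu^2\di y\leq C\|u(\cdot,z)\|_{H^1}^2 .
\end{equation}

For $h>0$, let $k_j=2\delta+(1-2^{-j})h$ and $g_j=(u+z-k_j)_+$ on $\Sigma$. The set $\{g_j>0\}$ has finite measure, and $g_j\leq u$ on it. Let $\chi(z)$ be Lipschitz and vanish outside $(-\delta,\delta)$. Testing $\nabla\cdot(e^V\nabla(u+z))=e^{V/n}u$ with $\chi^2g_j$ gives
\begin{equation}\label{eq:cacc}
 \int\chi^2\,\mathsf e_z(g_j)\di z\leq4\int\chi'^2\int e^Vg_j^2\di y\di z .
\end{equation}
Choose nested intervals $(-\delta,\delta)=J_0\supset J_1\supset\cdots\supset(-\delta/2,\delta/2)$ such that the good values in each of the two components of $J_j\setminus J_{j+1}$ have measure $2^{-j-3}\delta$. This is possible because these measures add up to $\delta/4$. Let $I_j=\int_{J_j}\mathsf e_z(g_j)\di z$.

By Chebyshev's inequality, each component of $J_j\setminus J_{j+1}$ contains a set of good values of measure $2^{-j-4}\delta$ on which $\mathsf e_z(g_j)\leq C2^jI_j$. Let $\chi=1$ on $J_{j+1}$ and $\chi=0$ outside $J_j$, with $|\chi'|$ constant on these two sets and zero elsewhere. Then $\int\chi'^2\leq C2^j$. Since $g_{j+1}^2\leq2^{j+1}g_j^3/h$, \eqref{eq:slice} and \eqref{eq:cacc} give
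\[
 I_{j+1}\leq C\,16^jh^{-1}I_j^{3/2}\qquad\text{for }j\geq1 .
\]
For $j=0$, we instead select good values with $\|u(\cdot,z)\|_{H^1}^2\leq C\|u\|^2_{H^1(\Sigma)}$. The second inequality in \eqref{eq:slice} then yields $I_1\leq C\|u\|_{H^1(\Sigma)}^2$. The recursion implies $I_j\to0$ whenever $h>C_\delta\|u\|_{H^1(\Sigma)}$ with a sufficiently large $C_\delta$. For such $h$, we conclude that $u+z\leq2\delta+h$ for $|z|\leq\delta/2$.
\end{proof}

\end{document}
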